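\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsfonts, amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{\textbf{Logarithmic Rates of Coupling and Strong Approximation for Time
Dependent Empirical Processes of Fractional Brownian Motions}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent For the time dependent empirical process of $n$ independent
fractional Brownian motions with any Hurst index, we construct a Gaussian
coupling with the optimal uniform error $O(n^{-1/2}\log n)$ and a strong
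approximation with error $O(n^{-1/2}(\log n)^{3/2})$. The earlier rates, due to
Kevei and Mason, are slower than $n^{-1/22}$. At a single time point the second
result lowers the factor $(\log n)^2$ in the Koml\'os--Major--Tusn\'ady
approximation by a Kiefer process to $(\log n)^{3/2}$.
\end{abstract}

\section{Introduction}

This paper determines the best rate at which the time dependent empirical
process of $n$ independent fractional Brownian motions can be coupled with its
Gaussian limit. It also determines the best rate of strong approximation up to
a factor $\sqrt{\log n}$. The rates obtained do not depend on the Hurst index
$H$.

Weak convergence of this process on compact time intervals not containing zero
is due to Kuelbs, Kurtz and Zinn \cite{KKZ}. Kevei and Mason \cite{KM} made it
quantitative. Following Berthet and Mason \cite{BM}, they applied a finite
dimensional coupling of Zaitsev on a grid. Up to logarithmic factors they
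obtained the coupling rate $n^{-H/(12H+10)}$ and the strong approximation rates
$n^{-\tau}$, $\tau<H/(26H+20)$. For Brownian motion the two exponents are
$1/32$ and $1/66$. These results are applied to quantile processes in
\cite{KM2}, and we know of no later improvement of them.

General finite dimensional couplings, including the recent ones proved and
surveyed by Cattaneo, Masini and Underwood \cite{CMU}, cost a power of the size
of the grid in this problem, and hence a power of $n$. For some index classes
such a loss is unavoidable. Euclidean balls in dimension at least two are an
example; see Beck \cite{Beck} and Rio \cite{Rio}.

The benchmark is the uniform empirical process $e_n$ of $n$ observations on
$[0,1]$. Koml\'os, Major and Tusn\'ady (KMT) \cite{KMT} constructed Brownian
bridges $\beta^{(n)}$ with
\begin{equation}\label{kmt1}
\sup_{0\le u\le1}|e_n(u)-\beta^{(n)}(u)|=O\big(n^{-1/2}\log n\big)
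\quad\text{a.s.},
\end{equation}
and \emph{independent} Brownian bridges $\beta_1,\beta_2,\dots$ with
\begin{equation}\label{kmt2}
\sup_{0\le u\le1}\Big|e_n(u)-n^{-1/2}\sum_{i=1}^n\beta_i(u)\Big|
=O\big(n^{-1/2}(\log n)^2\big)\quad\text{a.s.}
\end{equation}
A detailed proof of (\ref{kmt2}) is in Castelle and Laurent-Bonvalot
\cite{CL}. The rate in (\ref{kmt1}) cannot be improved. As recalled in
\cite{KM}, the exponent $2$ in (\ref{kmt2}) is conjectured to be replaceable by
$1$. We prove the exact analog of (\ref{kmt1}) for the time dependent process,
and the analog of (\ref{kmt2}) with exponent $3/2$. To our knowledge this
exponent is new even for $e_n$.

The results are stated in Section \ref{s2} and proved in Section \ref{s3}. The
Appendix contains the general tools used in the proofs.

\section{Logarithmic rates for the time dependent empirical process}\label{s2}

\subsection{The empirical process and its Gaussian limit}

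Fix $0<H<1$. Let $B,B_1,B_2,\dots$ be independent continuous centered Gaussian
processes on $[0,\infty)$ with $B(0)=0$ and $E(B(t)-B(t'))^2=|t-t'|^{2H}$, all
with the same law. Write $\Phi$ and $\varphi$ for the standard normal
distribution function and density, and put
\[
v_n(t,x)=\frac1{\sqrt n}\sum_{i=1}^n\big(1\{B_i(t)\le x\}-\Phi(x/t^H)\big),
\qquad t>0,\ x\in\R .
\]
Let $G$ be the continuous centered Gaussian process on $(0,\infty)\times\R$
with the covariance of $v_1$. For $0<\gamma\le T<\infty$ set
\[
\|f\|_{\gamma,T}=\sup\{|f(t,x)|:\gamma\le t\le T,\ x\in\R\}.
\]
Throughout, $c$ and $C$ are positive finite constants that depend only on $H$
and may change from one occurrence to the next. A subscript indicates a further
dependence.

\subsection{Main coupling and strong approximation results}

Each of the four statements below sharpens the statement with the same number in
\cite{KM}. We begin with a fixed sample size.

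\begin{proposition}\label{p1}
For every $n\ge2$ and $z\ge0$ there is a probability space carrying
$B_1,\dots,B_n$ and a copy $G^{(n)}$ of $G$ such that, for all
$0<\gamma\le T<\infty$,
\[
P\Big\{\|v_n-G^{(n)}\|_{\gamma,T}>C\,\frac{\log n+z}{\sqrt n}\Big\}
\le\Big(1+\log\frac T\gamma\Big)e^{-z}.
\]
\end{proposition}

Take $z=2\log n$, and draw each $G^{(n)}$ from its conditional law given
$B_1,\dots,B_n$. This gives one probability space on which
$\|v_n-G^{(n)}\|_{\gamma,T}=O(n^{-1/2}\log n)$ a.s.

\begin{remark}\label{lower}
This rate is optimal, because at a fixed time $v_n$ is a classical empirical
process. We recall the known argument. Cut the $x$-axis into
$\lfloor n/\log n\rfloor$ intervals of equal probability. For $1<u<e$ each
interval holds at least $u\log n$ observations with probability
$n^{-(u\log u-u+1)+o(1)}$. Multinomial counts are negatively associated, so with
probability tending to one some interval does. With probability tending to one,
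the increments of $\sqrt n\,G^{(n)}$ over the intervals are all at most
$(\sqrt2+o(1))\log n$. Since $(e-1-\sqrt2)/2>1/7$, every coupling satisfies
\[
P\big\{\sqrt n\,\|v_n-G^{(n)}\|_{\gamma,T}\ge\tfrac17\log n\big\}\to1 .
\]
\end{remark}

A weight allows the time interval to reach the origin.

\begin{proposition}\label{p2}
Let $\kappa,T,\lambda>0$. For every large $n$ there is a probability space
carrying $B_1,\dots,B_n$ and a copy $G^{(n)}$ of $G$ such that
\[
P\Big\{\sup_{0<t\le T,\,x\in\R}t^\kappa|v_n(t,x)-G^{(n)}(t,x)|
>C_{\kappa,T,\lambda}\frac{\log n}{\sqrt n}\Big\}\le n^{-\lambda}.
\]
\end{proposition}

The main result treats all sample sizes at once.

\begin{theorem}\label{t1}
There is a probability space carrying $B_1,B_2,\dots$ and independent copies
$G_1,G_2,\dots$ of $G$ such that, for all $n\ge2$, $z\ge0$ and
$0<\gamma\le T<\infty$,
\[
P\Big\{\max_{m\le n}\Big\|\sqrt m\,v_m-\sum_{i=1}^mG_i\Big\|_{\gamma,T}
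>C\sqrt{\log n}\,(\log n+z)\Big\}\le\Big(1+\log\frac T\gamma\Big)e^{-z}.
\]
In particular, if $\exp(-n^\eta)\le\gamma_n\le T$ for some $\eta>0$ and all
large $n$, then
\begin{equation}\label{as}
\max_{m\le n}\Big\|\sqrt m\,v_m-\sum_{i=1}^mG_i\Big\|_{\gamma_n,T}
=O\big((\log n)^{3/2}\big)\quad\text{a.s.}
\end{equation}
\end{theorem}

\begin{theorem}\label{t2}
Let $w(t)=1/\log(e+|\log t|)$. On the space of Theorem \ref{t1}, for all
$n\ge2$ and $z\ge0$, with probability at least $1-e^{-z}$,
\[
\max_{m\le n}\ \sup_{t>0,\,x\in\R}w(t)
\Big|\sqrt m\,v_m(t,x)-\sum_{i=1}^mG_i(t,x)\Big|
\le C\sqrt{\log n}\,(\log n+z).
\]
The left side is therefore $O((\log n)^{3/2})$ a.s. For every $\kappa>0$ the
same holds, with a constant $C_{\kappa,T}$, for the weight $t^\kappa$ on
$(0,T]$.
\end{theorem}

\begin{remark}
In \cite[Theorem 1]{KM} the endpoint $\gamma$ is fixed and the right side of
(\ref{as}) is larger than $n^{1/2-1/46}$. In \cite[Proposition 1]{KM} it may
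decrease like $n^{-\eta}$ with $\eta<1/(5+5H)$. By Remark \ref{lower}, the
exponent $3/2$ in (\ref{as}) cannot be replaced by a number less than $1$. We do
not determine the best exponent in $[1,3/2]$.
\end{remark}

\subsection{Comments on the proofs}

We reveal each path gradually, from its coarse oscillations to its fine ones.
This turns $\sqrt m\,v_m$ into the terminal value of a continuous martingale. At
each instant its increment is Gaussian with an empirical covariance, and we
couple it with an increment having the expected covariance. Comparing a sum of
martingale embeddings with a Gaussian martingale in this way is the method of
Eldan, Mikulincer and Zhai \cite{EMZ}.

What is particular here is the embedding and the estimate of the cost of each
step. Only $O(\log n)$ dyadic scales matter. For one sample size they add
$O(\log n)$ in total to the quadratic variation of the error. For all $m\le n$
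together, a Haar expansion in the sample index, in the spirit of the dyadic
scheme of KMT, shows that each scale adds $O(\log n)$. The exponential
martingale inequality then gives errors of order $\log n$ and $(\log n)^{3/2}$,
respectively.

\subsection{An application to the Kiefer process}

Take $H=1/2$ and $\gamma=T=1$ in Theorem \ref{t1}. The variables
$\Phi(B_i(1))$ are uniform, and the processes $G_i(1,\Phi^{-1}(\cdot))$ are
independent Brownian bridges. This gives the following improvement of
(\ref{kmt2}).

\begin{corollary}
There are an absolute constant $C$ and a probability space carrying an i.i.d.\
uniform sequence and independent Brownian bridges $\beta_i$ such that, for all
$n\ge2$ and $z\ge0$,
\[
P\Big\{\max_{m\le n}\sup_{0\le u\le1}
\Big|\sqrt m\,e_m(u)-\sum_{i=1}^m\beta_i(u)\Big|
>C\sqrt{\log n}\,(\log n+z)\Big\}\le e^{-z}.
\]
\end{corollary}

\section{Proofs of the propositions and theorems}\label{s3}

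Subsections \ref{ss1}--\ref{ss3} reduce the results to a bound on a quadratic
variation. Subsection \ref{ss4} supplies the moment estimates, and Subsections
\ref{ss5} and \ref{ss6} prove the bound in the two cases.

We use the Lamperti transform $X(s)=e^{-Hs}B(e^s)$, $s\in\R$, which is
stationary with variance one. Until further notice $G(s,x)$ stands for
$G(e^s,e^{Hs}x)$. The error to be estimated is then
\[
D_m(s,x)=\sum_{i=1}^m\big(1\{X_i(s)\le x\}-\Phi(x)-G_i(s,x)\big).
\]

\subsection{A decomposition into scales}\label{ss1}

We use a variant of the familiar representation of fractional Brownian motion
as a superposition of pulses of all widths; compare \cite{CM}. Fix a $C^\infty$
function $\psi$ supported in $[-2,-1]$ and normalized by
\begin{equation}\label{norm}
\int_0^\infty u^{-2H-1}\int_\R\big(\psi(u+v)-\psi(v)\big)^2\,dv\,du=1 .
\end{equation}
For $r\ge1$ put
\[
\psi_r(\theta)=e^{-H\theta/r}\big\{\psi(re^{\theta/r}-r)-\psi(-r)\big\}.
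\]
For $r\ge3$ these functions are supported in $[-4,4]$, each of their
derivatives is bounded uniformly in $r$, and $\psi_r\to\psi$ as $r\to\infty$.
For $r\le3$ the expression in braces is constant on $\theta\ge0$, and it is
$O(e^{\theta/r})$ on $\theta\le0$, as are its derivatives. Hence, with
$c_0=\min(H,1-H)/3$,
\begin{equation}\label{psi}
|\psi_r^{(j)}(\theta)|\le C_je^{-c_0|\theta|},\qquad r\ge1,\ j\ge0 .
\end{equation}
Let $W$ be a white noise on $[1,\infty)\times\R$, and for $1\le r\le\infty$ set
\[
X^r(s)=\int_1^r\!\!\int_\R u^{-H}\psi_u\big(u(s-b)\big)\,W(du,db),
\qquad \delta_r^2=\Var\big(X^\infty(s)-X^r(s)\big).
\]

\begin{lemma}\label{scales}
The process $X^\infty$ is a version of $X$, and
$cr^{-H}\le\delta_r\le\min(1,Cr^{-H})$. For $r<\infty$ and $b\in\R$ the process
\begin{equation}\label{xi}
\xi(\theta)=X^r(b+\theta/r)/\delta_r
\end{equation}
is stationary and has a smooth version. Its law does not depend on $b$, and
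\[
\Var\xi(\theta)=\delta_r^{-2}-1,\qquad \Var\xi^{(j)}(\theta)\le C_j\quad(j\ge1).
\]
\end{lemma}

\begin{proof}
With $b'=b-\log u$, the kernel of $t^HX^\infty(\log t)$ is
$e^{Hb'}\{\psi(te^{-b'}-u)-\psi(-u)\}$. This vanishes for $t=0$. It also
vanishes for $u\le1$, so we may integrate over all $u\in\R$. By (\ref{norm}), the
squared $L^2$ distance between the kernels at $t$ and $t'$ is $|t-t'|^{2H}$.
This proves the first claim. The others follow from (\ref{psi}), from
$\psi_r\to\psi$, and from
\[
\delta_r^2=\int_r^\infty u^{-2H-1}\|\psi_u\|_{L^2}^2\,du,\qquad
\Var\partial_s^jX^r(s)=\int_1^ru^{2j-2H-1}\|\psi_u^{(j)}\|_{L^2}^2\,du .
\qedhere
\]
\end{proof}

For the process (\ref{xi}) put
\[
\ell(\theta)=\delta_r^2E\xi(\theta)\xi(0)
=1-\delta_r^2\big(1+\tfrac12E(\xi(\theta)-\xi(0))^2\big).
\]
By Lemma \ref{scales} we can fix $r_0\ge3$, depending only on $H$, such that
\begin{equation}\label{ell}
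\tfrac12\le\ell(\theta)\le1,\qquad 1-\ell(\theta)\le C\delta_r^2
\qquad(r\ge r_0,\ |\theta|\le5).
\end{equation}
For $r<r_0$ let $\chi_r(\theta)=1/\cosh(c_0\theta/2)$. For $r\ge r_0$ let
$\chi_r$ be one fixed smooth function with
$1_{[-4,4]}\le\chi_r\le1_{[-5,5]}$. In both cases $|\psi_r|\le C\chi_r^2$.

\subsection{The construction on a finite set}\label{ss2}

Fix $n\ge2$ and a finite set $\TT$ of points $(s,x)$. Let $W_1,\dots,W_n$ be
independent copies of $W$. An index $i$ marks objects built from $W_i$, and
$X_i=X_i^\infty$. Given $(r,b)$, we always write $\theta=r(s-b)$, and we define
i.i.d.\ vectors $A_i\in\R^\TT$ by
\[
A_i(s,x)=\chi_r(\theta)\,\varphi\big(x/\delta_r-\xi_i(\theta)\big).
\]
The process $M_i^r(s,x)=\Phi((x-X_i^r(s))/\delta_r)$ is a martingale in $r$. It
starts at $\Phi(x)$ and ends at $M_i^\infty(s,x)=1\{X_i(s)\le x\}$. By It\^o's
formula,
\begin{equation}\label{ito}
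dM_i^r(s,x)=\int_{b\in\R}\alpha_r(\theta)A_i(s,x)\,W_i(dr,db),\qquad
\alpha_r=-\frac{\psi_r}{r^H\delta_r\,\chi_r},
\end{equation}
where $0/0=0$. Note that $|\alpha_r|\le C\chi_r$.

Let $S=(EA_1A_1^\top)^{1/2}$, and let $\mathcal K$ be the compact set of linear
contractions $K:\R^n\to(\R^\TT)^n$. If $g$ and $g'$ are independent standard
Gaussian vectors in these two spaces, then
$\tilde g=Kg+(\Id-KK^\top)^{1/2}g'$ is standard Gaussian too. For
$f=(f_1,\dots,f_n)\in(\R^\TT)^n$ define
\begin{gather*}
Q_K(f)=E_{g,g'}\Big(\sum_{i=1}^n\langle f_i,\,g_iA_i-S\tilde g_i\rangle\Big)^2,\\
\hat\rho(f)^2=\sum_{i=1}^n\langle f_i,A_i\rangle^2,\qquad
\rho(f)^2=E\hat\rho(f)^2=\sum_{i=1}^n|Sf_i|^2 .
\end{gather*}
In $Q_K$ the $A_i$ are held fixed. All these quantities depend on $(r,b)$. Call
a seminorm \emph{Hilbertian} if its square is a quadratic form. By Lemma
\ref{gauss} in the Appendix, for a Hilbertian seminorm $q$ on a subspace
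$\mathcal F$ of $(\R^\TT)^n$,
\begin{equation}\label{key}
|\hat\rho-\rho|\le q\ \text{ on }\mathcal F
\quad\Longrightarrow\quad
Q_K\le q^2\ \text{ on }\mathcal F\text{ for some }K\in\mathcal K .
\end{equation}

Put $r_n=n^{1/H}$. Suppose that $K_{r,b}\in\mathcal K$ is a jointly measurable
function of $r$, $b$ and $X_1^r,\dots,X_n^r$, with $K_{r,b}=0$ for $r>r_n$. Let
$\mathbf W=(W_1,\dots,W_n)$, let $\mathbf W'$ be an independent
$(\R^\TT)^n$-valued white noise, and define martingales starting at zero by
\begin{gather*}
\widetilde W(dr,db)=K_{r,b}\mathbf W(dr,db)
+(\Id-K_{r,b}K_{r,b}^\top)^{1/2}\mathbf W'(dr,db),\\
dG_i^r(s,x)=\int_{b\in\R}\alpha_r(\theta)\,\big(S\widetilde W_i(dr,db)\big)(s,x).
\end{gather*}
The continuous martingale $(G_i^r)_{i\le n}$ has a deterministic, block
diagonal bracket. By (\ref{ito}) this bracket is the expected bracket of
$(M_i^r)_{i\le n}$. By L\'evy's characterization the martingale is Gaussian. Its
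terminal values $G_1,\dots,G_n$ are therefore independent copies of the
restriction of $G$ to $\TT$, however the $K_{r,b}$ were chosen.

Let $f^{m,s,x}\in(\R^\TT)^n$ have its first $m$ components equal to the
coordinate vector of $(s,x)$, and its other components zero. The quadratic
variation of $\sum_{i\le m}(M_i^r-G_i^r)(s,x)$ at $r=r_n$ is at most
$C\,\mathcal V_m(s,x)$, where
\begin{equation}\label{V}
\mathcal V_m(s,x)=\int Q_{K_{r,b}}(f^{m,s,x})\,d\mu,\qquad
\mu(dr,d\theta)=1_{[1,r_n]}(r)\,\chi_r(\theta)^2\,\frac{dr}r\,d\theta,
\end{equation}
and $b=s-\theta/r$. The total mass of $\mu$ is at most $C\log n$.

\subsection{From a grid to the whole plane}\label{ss3}

Consider the grid $\TT_n=(n^{-2/H}\mathbb Z)\times\{j/n:|j|\le n^2\}$.

\begin{lemma}\label{reduce}
Let $\mathcal M\subset\{1,\dots,n\}$, $\mathcal L\subset[2\log n,\infty)$ and
$v\ge1$. Suppose that for every finite $\TT\subset\TT_n$ the $K_{r,b}$ can be
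chosen so that
\[
P\{\mathcal V_m(s,x)>vL\}\le3e^{-L}
\qquad(m\in\mathcal M,\ (s,x)\in\TT,\ L\in\mathcal L).
\]
Then $X_1,\dots,X_n$ can be coupled with independent copies $G_1,\dots,G_n$ of
$G$ so that, for every interval $J$ of length one and every $L\in\mathcal L$,
\[
P\Big\{\max_{m\in\mathcal M}\sup_{J\times\R}|D_m|>C\sqrt v\,L\Big\}\le n^Ce^{-L}.
\]
\end{lemma}

\begin{proof}
Fix $\TT$, $m$, $(s,x)$ and $L$. By (\ref{expmart}), the part of $D_m(s,x)$
accumulated up to $r_n$ exceeds $C\sqrt v\,L$ in absolute value with probability
at most $5e^{-L}$. For the rest, use $\Phi(1-\Phi)\le C\varphi$ to get, at
$r=r_n$,
\[
E|M_i^\infty-M_i^r|=2EM_i^r(1-M_i^r)
\le CE\varphi\Big(\frac{x-X^r(s)}{\delta_r}\Big)=C\delta_r\varphi(x)\le\frac Cn .
\]
So (\ref{chernoff}) applies to the variables $|M_i^\infty-M_i^{r_n}|\le1$. Also
$\sum_{i\le m}(G_i-G_i^{r_n})(s,x)$ is centered Gaussian with variance at most
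$C$. Hence
\begin{equation}\label{point}
P\{|D_m(s,x)|>C\sqrt v\,L\}\le Ce^{-L}.
\end{equation}

The variables $X(s)+X(s')$ and $X(s)-X(s')$ are independent, and the second has
standard deviation at most $C|s-s'|^H$. Conditioning on it gives
\begin{equation}\label{incr}
E\big(G(s,x)-G(s',x')\big)^2\le C\big(|s-s'|^H+|\Phi(x)-\Phi(x')|\big).
\end{equation}
Thus $G$ is a random element of the Polish space
$C(\R\times[-\infty,\infty])$. By the gluing lemma we may extend
$(G_1,\dots,G_n)$ from $\TT$ to independent copies of the whole process. Now
let $\TT$ increase to $\TT_n$. The joint laws of $(X_i)_{i\le n}$ and
$(G_i)_{i\le n}$ have fixed marginals, so a subsequence converges weakly. Each
$D_m(s,x)$ is an a.s.\ continuous functional, because $P\{X_i(s)=x\}=0$. Under
the limit law, (\ref{point}) therefore holds at all points of $\TT_n$.

The grid cuts the plane into closed rectangles, some of them unbounded in $x$.
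At most $n^C$ of them meet $J\times\R$. Fix one,
$[s_0,s_0+n^{-2/H}]\times\Delta$. If $1\{X(s)\le x\}$ is not constant on it,
then either $X(s_0)$ is within $1/n$ of $\Delta$, or
$\sup|X(s)-X(s_0)|>1/n$, the supremum being over the rectangle. This supremum
has mean at most $Cn^{-2}$, by the self-similarity and stationary increments of
$B$. So both events have probability at most $C/n$. The oscillation of $\Phi$ on
$\Delta$ is also at most $C/n$. By (\ref{chernoff}), with probability at least
$1-e^{-L}$ the empirical part of every $D_m$ oscillates by at most $CL$ on the
rectangle.

By (\ref{incr}), the rectangle has diameter at most $Cn^{-1/2}$ in the $L^2$
metric of $G$. For $u\le1$ it is covered by $Cu^{-2-2/H}$ balls of radius
$un^{-1/2}$. By the inequalities of Dudley and Borell, $\sum_{i\le m}G_i$, which
has the law of $\sqrt m\,G$, oscillates on it by more than $C\sqrt L$ with
probability at most $e^{-L}$. A union bound over $m$, the rectangles and their
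corners completes the proof.
\end{proof}

\subsection{Localization and a moment bound}\label{ss4}

Fix $(r,b)$, and write $\delta=\delta_r$ and $\chi=\chi_r$. We distribute each
path over \emph{cells} $a$ according to its position. If $r\ge r_0$, let $\nu$
be Lebesgue measure on $\R$ and put
\[
\pi_a=\varphi(a-\xi(0)),\qquad p_a=E\pi_a=\delta\varphi(\delta a),\qquad
\zeta=\xi-(\xi(0)+Z)\ell,
\]
where $Z$ is an independent standard normal variable. If $r<r_0$, there is a
single cell: $\nu$ is the unit mass at $a=0$, $\pi_0=p_0=1$ and $\zeta=\xi$. In
both cases
\begin{equation}\label{tilt}
0<\pi_a\le1,\qquad\int\pi_a\,\nu(da)=1,\qquad
E\big[\pi_aF(\xi-a\ell)\big]=p_a\,EF(\zeta)
\end{equation}
for every measurable $F\ge0$. Indeed, for $r\ge r_0$, $\pi_a$ is the conditional
density of $\xi(0)+Z$ given $\xi$, and $\zeta$ is the residual of the regression
of $\xi$ on $\xi(0)+Z$. This also shows that
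$\Var\zeta(\theta)\le E(\xi(\theta)-\xi(0)-Z)^2$ and
$\Var\zeta^{(j)}\le\Var\xi^{(j)}$. So in both cases
\begin{equation}\label{zeta}
\Var\zeta^{(j)}(\theta)\le C_j\qquad(j\ge0,\ \theta\in\operatorname{supp}\chi).
\end{equation}

For a function $g(\theta,y)$ with unitary Fourier transform $\hat g$, let
\[
\|g\|_{(\alpha)}^2=\iint(1+u^2)^\alpha(1+v^2)^\alpha|\hat g(u,v)|^2\,du\,dv .
\]
Thus $\|g\|_{(1)}^2$ is the sum of the squared $L^2$ norms of $g$,
$\partial_\theta g$, $\partial_yg$ and $\partial_\theta\partial_yg$. Let
$\mathbb H$ be the real Hilbert space with norm $\|\cdot\|=\|\cdot\|_{(2/3)}$.
Since $2/3>1/2$, we have $\sup|g|\le C\|g\|$. Consider the random element
\[
Y(\theta,y)=\chi(\theta)\,\varphi(y-\zeta(\theta))
\]
of $\mathbb H$. Let $\sigma_1^2\ge\sigma_2^2\ge\cdots$ be the positive
eigenvalues of $E\,Y\otimes Y$, and let $\phi_j$ be corresponding orthonormal
eigenvectors. They depend only on $r$, and we choose them measurably in $r$.
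With $Y_j=\langle Y,\phi_j\rangle$ we have $Y=\sum_jY_j\phi_j$ a.s.\ and
$EY_jY_k=\sigma_j^21\{j=k\}$.

\begin{lemma}\label{gain}
There are $\varepsilon\in(0,1)$ and $\beta>2$, depending only on $H$, such that
\[
\|Y_j\|_{L^{2\beta}}\le C\sigma_j^{1/2+\varepsilon}\ \text{ for all }j,
\qquad\sum_j\sigma_j^\varepsilon\le C .
\]
\end{lemma}

\begin{proof}
Let $\mathcal N=-\partial_\theta^2-\partial_y^2+\theta^2+y^2$ be the Hermite
operator. Its $j$th eigenvalue is of order $\sqrt j$, and
$\|g\|\le\|g\|_{(1)}\le C\|\mathcal Ng\|_{(0)}$. Let $\Pi_j$ be the $L^2$
projection on its first $j$ eigenfunctions. Since $\chi$ is a Schwartz function,
(\ref{zeta}) gives $E\|\mathcal N^kY\|_{(0)}^2\le C_k$ for every $k$. Hence
$\sigma_1\le C$ and, by the min-max principle,
\[
\sigma_{j+1}^2\le E\|Y-\Pi_jY\|^2\le C_kj^{-k}.
\]
This proves the second claim for every fixed $\varepsilon>0$.

For the first claim, let $P_t$ be the Ornstein--Uhlenbeck semigroup acting on
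functionals of $\zeta$. We shall run it backwards for a short time. Let
$\eta>0$ be small. For complex $z$ with $|z|\le2\eta$ put
$\Sigma_z(\theta)=1+(1-e^{-2z})\Var\zeta(\theta)$ and
\[
Y^{[z]}(\theta,y)=\frac{\chi(\theta)}{\sqrt{2\pi\Sigma_z(\theta)}}
\exp\Big(-\frac{(y-e^{-z}\zeta(\theta))^2}{2\Sigma_z(\theta)}\Big),
\qquad F_z=\langle Y^{[z]},\phi_j\rangle .
\]
On the support of $\chi$, both $\Sigma_z$ and $e^{-z}$ are $1+O(\eta)$. So the
real part of the exponent is at most $-(y-\zeta)^2/4+C\eta^2\zeta^2$.
Consequently $Y^{[z]}$ and its derivatives $\partial_\theta$, $\partial_y$,
$\partial_\theta\partial_y$ are bounded in modulus by
\[
C(\chi+|\chi'|)\,(1+|\zeta|+|\zeta'|)^3\,e^{C\eta^2\zeta^2}\,e^{-(y-\zeta)^2/8},
\]
with $C$ independent of $\eta$. By (\ref{zeta}) and Minkowski's inequality,
$F^*=\sup_{|z|\le2\eta}|F_z|$ satisfies $\|F^*\|_{L^p}\le C_\eta$ for
$p=c\eta^{-2}$. By dominated convergence, $F_z$ is a.s.\ holomorphic in
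$|z|<2\eta$.

For real $0\le t<2\eta$, Mehler's formula and the convolution rule for normal
densities give
\[
F_t=P_tY_j,\qquad P_tF_{-t}=Y_j .
\]
By the first identity and analytic continuation, the component of $F_z$ in the
$k$th Wiener chaos is $e^{-kz}$ times that of $Y_j$. Thus
$\|F_z\|_{L^2}=\sigma_j$ when $z$ is imaginary.

In the half disc $\{|z|<\eta,\ \operatorname{Re}z<0\}$, the harmonic measure of
the diameter seen from $-t$ is $1-\frac4\pi\arctan(t/\eta)$. Choose $t$ so that
it equals $\vartheta=\frac12+\eta^2$. Since $\tan(\pi/8)>1/3$, we have
$t\ge\eta/3$ for small $\eta$. Subharmonicity of $\log|F_z|$ and Jensen's
inequality give $|F_{-t}|\le\bar F^{\vartheta}(F^*)^{1-\vartheta}$. Here
$\bar F$ is an average of $|F_z|$ over the diameter with nonrandom weights, so
$\|\bar F\|_{L^2}\le\sigma_j$. By H\"older's inequality,
\[
\|F_{-t}\|_{L^{p_0}}\le C_\eta\sigma_j^\vartheta,\qquad
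\frac1{p_0}=\frac\vartheta2+\frac{1-\vartheta}p=\frac14+O(\eta^2).
\]
By hypercontractivity (\ref{nelson}), $Y_j=P_tF_{-t}$ satisfies the same bound
in $L^{2\beta}$, where
\[
2\beta=1+e^{2t}(p_0-1)\ge4+2\eta-O(\eta^2).
\]
Fix $\eta$ so small that this exceeds $4$, and take $\varepsilon=\eta^2$.
\end{proof}

We use Lemma \ref{gain} through the quantities
\[
U=\sum_j\frac{Y_j^2}{\sigma_j^{1+\varepsilon}},\qquad
\omega_j=\big(\log(e+1/\sigma_j)\big)^{-2/3},\qquad
\Lambda=\|Y\|\Big(\sum_j\frac{Y_j^2}{\omega_j}\Big)^{1/2}.
\]
Note that $\sum_jY_j^2/\sigma_j\le CU$, $\omega_j\le1$ and $\|Y\|^2\le\Lambda$.

\begin{lemma}\label{moments}
We have $EU^\beta\le C$ and $E(U^2e^{c\Lambda})\le C$. For every $(\theta,y)$
the numbers $\bar\phi_j=\phi_j(\theta,y)$ satisfy
\begin{gather}
\sum_j\bar\phi_j^2\le C,\qquad
\sum_j\omega_j\bar\phi_j^2\le C(1+y^2)^{-2/3},\label{ev}\\
\Theta:=\sum_j\frac{|\bar\phi_jY_j|}{\sqrt{\sigma_j}}\le Ce^{-cy^2}\sqrt U .
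\label{Theta}
\end{gather}
\end{lemma}

\begin{proof}
Lemma \ref{gain} gives $\|U\|_{L^\beta}\le C\sum_j\sigma_j^\varepsilon\le C$. The
norm $\|Y\|_{(0)}$ is nonrandom and lies between $c$ and $C$. Hence
$\|Y\|\ge c$ and, by H\"older's inequality,
\[
\|Y\|^3\le\|Y\|_{(0)}\|Y\|_{(1)}^2\le C+C\int\chi^2(\zeta')^2\,d\theta .
\]
So $Ee^{c\|Y\|^3}\le C$, by Jensen's inequality and (\ref{zeta}). Apply Jensen's
inequality also to the concave function $(\log(e+u))^{2/3}$, with weights
$Y_j^2/\|Y\|^2$. It yields
\[
\Lambda\le C\|Y\|^2\big(\log(e+U)\big)^{1/3}\le C\big(\|Y\|^3+\log(e+U)\big).
\]
Thus $Ee^{c\Lambda}\le C$. Since $\beta>2$, H\"older's inequality gives
$E(U^2e^{c\Lambda})\le C$ with a smaller $c$.

The first bound in (\ref{ev}) is Bessel's inequality for the evaluation
functional. By (\ref{zeta}), for some $c_1>0$ depending only on $H$,
\begin{equation}\label{EY}
\sum_j\sigma_j^2\bar\phi_j^2=EY(\theta,y)^2\le Ce^{-c_1y^2}.
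\end{equation}
The indices with $\sigma_j\ge e^{-c_1y^2/4}$ therefore contribute at most
$Ce^{-c_1y^2/2}$ to the second sum in (\ref{ev}). The other indices have
$\omega_j\le C(1+y^2)^{-2/3}$. Finally
$\Theta^2\le U\sum_j\sigma_j^\varepsilon\bar\phi_j^2
\le CU(\sum_j\sigma_j^2\bar\phi_j^2)^{\varepsilon/2}$, which proves
(\ref{Theta}).
\end{proof}

We now express $\hat\rho$ and $\rho$ in these coordinates. Put
\[
Y_i^a(\theta,y)=\chi(\theta)\varphi\big(y-\xi_i(\theta)+a\ell(\theta)\big),
\qquad Y_{ij}^a=\langle Y_i^a,\phi_j\rangle,\qquad
y_a=x/\delta-a\ell(\theta).
\]
Then $A_i(s,x)=Y_i^a(\theta,y_a)$ for every $a$. By (\ref{tilt}),
\begin{equation}\label{tiltY}
E\big[\pi_{i,a}F(Y_i^a)\big]=p_a\,EF(Y).
\end{equation}
By (\ref{ell}), for $\theta\in\operatorname{supp}\chi$,
\begin{equation}\label{sumcells}
\int e^{-cy_a^2}\,\nu(da)\le C\int(1+y_a^2)^{-2/3}\,\nu(da)\le C .
\end{equation}
In the cell $a$ we associate with $f\in(\R^\TT)^n$ the square summable array
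$f(i,j)=\sum_{(s,x)\in\TT}f_i(s,x)\phi_j(\theta,y_a)$. On all square summable
arrays define
\[
\hat\rho_a(f)^2=\sum_i\pi_{i,a}\Big(\sum_jf(i,j)Y_{ij}^a\Big)^2,\qquad
\rho_a(f)^2=E\hat\rho_a(f)^2=p_a\sum_{i,j}\sigma_j^2f(i,j)^2 .
\]
Almost surely $\hat\rho^2=\int\hat\rho_a^2\,d\nu$, and
$\rho^2=\int\rho_a^2\,d\nu$. The triangle inequality in $L^2(\nu)$ gives
\begin{equation}\label{local}
(\hat\rho-\rho)^2\le\int(\hat\rho_a-\rho_a)^2\,\nu(da).
\end{equation}
The array of $f^{m,s,x}$ is $1\{i\le m\}\bar\phi_j$. Here and below,
$\bar\phi_j$ and $\Theta$ are evaluated at $(\theta,y_a)$.

\subsection{Proofs of Propositions \ref{p1} and \ref{p2}}\label{ss5}

The next lemma says that the cells near a given point have a given probability
on only a bounded number of scales.

\begin{lemma}\label{levels}
Let $\eta>0$, $x\in\R$ and $p>0$, and let $\mathcal E$ consist of the three
numbers $0$, $H^{-1}\log(\varphi(x)/p)$ and $H^{-1}\log\max(1,|x|)$. For all
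$r\ge1$ and $\theta\in\operatorname{supp}\chi_r$,
\[
\int e^{-\eta y_a^2-\eta|\log(p_a/p)|}\,\nu(da)
\le C_\eta\exp\big(-c_\eta\dist(\log r,\mathcal E)\big).
\]
\end{lemma}

\begin{proof}
For $r<r_0$ this is clear, since $0\in\mathcal E$. Let $r\ge r_0$. Recall that
$\log\delta=-H\log r+O(1)$, $p_a=\delta\varphi(\delta a)$ and
$\delta a=(x-\delta y_a)/\ell(\theta)$.

Suppose that $\delta|x|\le1$. By (\ref{ell}),
$|(\delta a)^2-x^2|\le C(1+y_a^2)$. Hence
\[
|\log(p_a/p)|\ge|\log(\delta\varphi(x)/p)|-C(1+y_a^2).
\]
After decreasing the coefficient of $|\log(p_a/p)|$, we bound the integral by
$C_\eta\exp(-c_\eta|\log(\delta\varphi(x)/p)|)$.

Suppose that $\delta|x|>1$. On each of the two half lines
$|\delta a|\ge|x|/2$, the function $a\mapsto\log p_a$ is monotone, with
derivative at least $\delta|x|/2$ in absolute value. For the other $a$ we have
$|y_a|\ge|x|/(2\delta)\ge\delta|x|/2$. Each region contributes at most
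$C_\eta/(\delta|x|)=C_\eta e^{-|\log(\delta|x|)|}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p1}]
Fix $L\ge2\log n$ and a finite set $\TT\subset\TT_n$.

\smallskip\noindent\textbf{Step 1. Choice of $K_{r,b}$.}
Let $\mathcal F$ consist of the $f$ with $f_1=\dots=f_n$, and write $f(j)$ for
$f(i,j)$. Fix $\tau\in(1/\beta,1/2)$, depending only on $H$. Let $\iota_{i,a}$
be the indicator of the event
\[
np_a\ge L\quad\text{and}\quad U(Y_i^a)\le(np_a/L)^\tau .
\]
Define $\hat\rho_{a,0}$ like $\hat\rho_a$, with $\pi_{i,a}(1-\iota_{i,a})$ in
place of $\pi_{i,a}$, and put $\rho_{a,0}^2=E\hat\rho_{a,0}^2$. Define sequences
depending linearly on $f$ by
\[
V_{i,a}(j)=\frac{\pi_{i,a}\iota_{i,a}Y_{ij}^a}{\sigma_j\sqrt{np_a}}
\Big(f(j)Y_{ij}^a+2\sum_{k>j}f(k)Y_{ik}^a\Big),\qquad
R_af=\sum_{i=1}^n(V_{i,a}-EV_{i,a}).
\]
Expanding the squares gives
\[
\hat\rho_a(f)^2-\rho_a(f)^2=\sum_j\sqrt{np_a}\,\sigma_jf(j)\,(R_af)(j)
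+\hat\rho_{a,0}(f)^2-\rho_{a,0}(f)^2 .
\]
The sum is at most $\rho_a(f)|R_af|$ in absolute value, where $|\cdot|$ is the
$\ell^2$ norm. Divide by $\hat\rho_a(f)+\rho_a(f)$ and use (\ref{local}). We get
$|\hat\rho-\rho|\le q$ on $\mathcal F$, where
\[
q(f)^2=3\int\big(|R_af|^2+\hat\rho_{a,0}(f)^2+\rho_{a,0}(f)^2\big)\,\nu(da).
\]
The estimates below show that $q$ is a.s.\ finite. Fix a dense sequence in
$\mathcal K$. For $r\le r_n$ let $K_{r,b}$ be its first member such that
\[
Q_K(f^{n,s,x})\le q(f^{n,s,x})^2+1\quad\text{for all }(s,x)\in\TT .
\]
By (\ref{key}) there is a.s.\ such a member. If there is none, put $K_{r,b}=0$.

Now fix $(s,x)\in\TT$ and take $f=f^{n,s,x}$. Let
$\bar\mu=\nu(da)\,\mu(dr,d\theta)$, a measure on triples $(r,\theta,a)$. As
functions of the triple, the $V_{i,a}$ define i.i.d.\ elements $V_i$ of
$L^2(\bar\mu;\ell^2)$. Put
$\Xi_i=\int\pi_{i,a}(1-\iota_{i,a})A_i(s,x)^2\,d\bar\mu$. By (\ref{V}),
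\begin{equation}\label{Vn}
\mathcal V_n(s,x)\le3\Big\|\sum_i(V_i-EV_i)\Big\|^2
+3\sum_i(\Xi_i+E\Xi_i)+C\log n .
\end{equation}
Integrating the bound of Lemma \ref{levels} gives
\begin{equation}\label{carleson}
\sup_{p>0}\int e^{-\eta y_a^2-\eta|\log(p_a/p)|}\,d\bar\mu\le C_\eta .
\end{equation}

\smallskip\noindent\textbf{Step 2. The first term of (\ref{Vn}).}
Since $\sum_{k\ge j}|\bar\phi_kY_k|\le\sqrt{\sigma_j}\,\Theta$, inequality
(\ref{Theta}) gives
\begin{equation}\label{VF}
|V_{1,a}|\le Cn^{-1/2}e^{-cy_a^2}\iota_{1,a}F,\qquad
F=\pi_{1,a}U(Y_1^a)/\sqrt{p_a}.
\end{equation}
By (\ref{tiltY}) and Lemma \ref{moments}, $\|F\|_{L^u}\le Cp_a^{1/u-1/2}$ for
$1\le u\le\beta$. Taking $u=2$ and using (\ref{sumcells}), we obtain
$nE\|V_1\|^2\le C\log n$.

Consider two triples, and mark the quantities attached to the second by a
prime. If $p'\le p$, H\"older's inequality with exponents $\beta$ and
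$\beta/(\beta-1)$ gives $EFF'\le C(p'/p)^{1/2-1/\beta}$. So in all cases
\[
nE|V_{1,a}|\,|V'_{1,a'}|\le C\exp\big(-cy^2-c(y')^2-c|\log(p/p')|\big).
\]
By (\ref{carleson}), the integral of this symmetric kernel in either variable is
at most $C$. Schur's test yields $nE\langle u,V_1\rangle^2\le C\|u\|^2$ for all
$u\in L^2(\bar\mu;\ell^2)$.

Finally, by (\ref{VF}) and the definition of $\iota_{1,a}$,
\[
|V_{1,a}|^2\le CL^{-1}e^{-cy_a^2}(np_a/L)^{-(1-2\tau)}1\{np_a\ge L\}.
\]
Hence $\|V_1\|^2\le C/L$, by (\ref{carleson}) with $p=L/n$. Lemma \ref{conc} now
shows that the first term of (\ref{Vn}) is at most $CL$ with probability at
least $1-2e^{-L}$.

\smallskip\noindent\textbf{Step 3. The second term of (\ref{Vn}).}
We claim that
\[
E\big[\pi_{1,a}(1-\iota_{1,a})A_1(s,x)^2\big]
\le C\,\frac Ln\,e^{-cy_a^2-c|\log(np_a/L)|}.
\]
If $np_a<L$, this follows from (\ref{tiltY}) and (\ref{EY}). Otherwise the left
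side is $p_aE[Y(\theta,y_a)^2;\,U>(np_a/L)^\tau]$. The event here has
probability at most $C(np_a/L)^{-\beta\tau}$, and $\beta\tau>1$. The claim then
follows from H\"older's inequality, $0\le Y\le1$ and (\ref{EY}).

Take $\mathcal E$ from Lemma \ref{levels} with $p=L/n$. For $k\ge0$ let
$\Xi^{(k)}$ be the part of the integral $\Xi_1$ where
$k\le\dist(\log r,\mathcal E)<k+1$. Then $\Xi^{(k)}\le C$, because
$\int\pi_{1,a}\,d\nu=1$. Also $E\Xi^{(k)}\le C(L/n)e^{-ck}$, by the claim and
Lemma \ref{levels}. For a small constant $c'>0$, telescoping gives
\[
E(e^{c'\Xi_1}-1)\le\sum_{k\ge0}c'e^{c'C(k+1)}E\Xi^{(k)}\le CL/n .
\]
By (\ref{chernoff}), the second term of (\ref{Vn}) is at most $CL$ with
probability at least $1-e^{-L}$.

Thus Lemma \ref{reduce} applies with $\mathcal M=\{n\}$, $\mathcal L=\{L\}$ and
$v=C$. Take $G^{(n)}=n^{-1/2}\sum_{i\le n}G_i$ and $L=z+C\log n$ with $C$ large.
Covering $[\log\gamma,\log T]$ by at most $1+\log(T/\gamma)$ unit intervals
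completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p2}]
Here we use the original variables $(t,x)$. Apply Proposition \ref{p1} with
$z=(\lambda+1)\log n$ and $\gamma=n^{-1/\kappa}$. For $t\le\gamma$ we have
$t^\kappa|v_n(t,x)|\le n^{-1/2}$. By self-similarity,
$\sup_{t\le\gamma,x}t^\kappa|G|$ has the law of
$n^{-1}\sup_{t\le1,x}t^\kappa|G|$. The last supremum has mean at most
$\sum_{j\ge0}e^{-j\kappa}E\|G\|_{1/e,1}<\infty$. By Borell's inequality,
$\sup_{t\le\gamma,x}t^\kappa|G|$ exceeds $n^{-1/2}$ with probability at most
$e^{-cn}$ for large $n$.
\end{proof}

\subsection{Proofs of Theorems \ref{t1} and \ref{t2}}\label{ss6}

The main step is to control all partial sums at a single pair $(r,b)$.

\begin{lemma}\label{seq}
Let $n\ge2$ be a power of two and let $L\ge2\log n$. Fix $(r,b)$ and $\TT$.
There is a random Hilbertian seminorm $q$ on $(\R^\TT)^n$ such that
$|\hat\rho-\rho|\le q$ a.s.\ and
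\[
P\{q(f^{m,s,x})^2>CL\}\le3e^{-L}\qquad(m\le n,\ (s,x)\in\TT).
\]
\end{lemma}

\begin{proof}
Points with $\chi(\theta)=0$ contribute nothing to $\hat\rho$ or $\rho$, so we
discard them.

Let $(h_I)$ be the orthonormal Haar basis of $\R^n$. It is indexed by the dyadic
blocks $I\subset\{1,\dots,n\}$ with $|I|\ge2$, together with
$I=\{1,\dots,2n\}$ for the constant vector. Thus $|h_I|\le(2/|I|)^{1/2}1_I$.
Given $m$, put $d_i=|i-m|+1$, so that $\#\{i:d_i\le u\}\le2u$ for all $u>0$. Let
$\Pi$ be the projection on the $h_I$ whose lengths $|I|$ lie in a given
subinterval of $(0,u]$. Then
\begin{equation}\label{haar}
|\Pi1_{[1,m]}(i)|\le1\{d_i\le u\}.
\end{equation}
Indeed, if the constant vector is not among these $h_I$, then $\Pi1_{[1,m]}$ is
the difference of two block averages of $1_{[1,m]}$. They take values in $[0,1]$
and agree outside a block of length at most $u$ containing $m$. If the constant
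vector is among them, then $\Pi1_{[1,m]}$ is a single block average and
$u\ge2n$.

\smallskip\noindent\textbf{Step 1. The seminorm.}
Fix a cell $a$. For an array $f$ write $\hat f(I,j)=\sum_ih_I(i)f(i,j)$. Call
the pair $(I,j)$ \emph{coarse} if
\[
|I|\,p_a\sigma_j^2\ge L\omega_j .
\]
There are finitely many coarse pairs. Write $f=f'+f''$, where $f'$ retains the
coarse coefficients. We order the coarse pairs by the size of $|I|\sigma_j$. For
a coarse pair $(I,j)$ let $f_{I,j}$ be the array with coefficients
\[
\widehat{f_{I,j}}(J,k)=\widehat{f'}(J,k)
\big(1\{|J|\sigma_k<|I|\sigma_j\}+1\{|J|\sigma_k\le|I|\sigma_j\}\big).
\]
Define vectors indexed by the coarse pairs, and depending linearly on $f$, by
\begin{gather*}
\Psi_{i,a}(Y)_{I,j}=\frac{h_I(i)Y_j}{\sigma_j\sqrt{p_a}}\sum_kf_{I,j}(i,k)Y_k,\\
V_{i,a}=\pi_{i,a}\Psi_{i,a}(Y_i^a),\qquad R_af=\sum_i(V_{i,a}-EV_{i,a}).
\end{gather*}
Expanding the squares gives
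\[
\hat\rho_a(f')^2-\rho_a(f')^2
=\sum_{(I,j)\text{ coarse}}\sqrt{p_a}\,\sigma_j\hat f(I,j)\,(R_af)_{I,j}.
\]
This is at most $\rho_a(f')|R_af|$ in absolute value, so
$|\hat\rho_a(f')-\rho_a(f')|\le|R_af|$. By the triangle inequality and
(\ref{local}), $|\hat\rho-\rho|\le q$ with
\begin{equation}\label{qseq}
q(f)^2=3\int\big(|R_af|^2+\hat\rho_a(f'')^2+\rho_a(f'')^2\big)\,\nu(da).
\end{equation}
From now on $f=f^{m,s,x}$. These vectors span $(\R^\TT)^n$, so the moment bounds
below also show that $q$ is a.s.\ finite. By (\ref{haar}),
\begin{equation}\label{supp}
\begin{split}
|f_{I,j}(i,k)|&\le2|\bar\phi_k|\,1\{d_i\sigma_k\le|I|\sigma_j\},\\
|f''(i,j)|&\le|\bar\phi_j|\,1\{d_ip_a\sigma_j^2\le L\omega_j\}.
\end{split}
\end{equation}

\smallskip\noindent\textbf{Step 2. Pathwise bounds.}
Put $N_{i,a}(Y)=(\sum_jf''(i,j)Y_j)^2$ and $\Gamma_a=e^{-cy_a^2}U^2/p_a$, with
$c$ small. We show that, for every vector $u=(u_{I,j})$,
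\begin{align}
\sqrt L\,|\Psi_{i,a}(Y)|+N_{i,a}(Y)&\le C\Lambda,\label{b1}\\
L|\Psi_{i,a}(Y)|^2+N_{i,a}(Y)^2&\le CL\,\Gamma_a/d_i,\label{b2}\\
\sum_i\langle u,\Psi_{i,a}(Y)\rangle^2&\le C\,\Gamma_a|u|^2.\label{b3}
\end{align}
Each $i$ lies in one block of each length, so
$\sum_{|I|\ge v}h_I(i)^2\le4/v$ for every $v>0$.

By (\ref{ev}) and (\ref{supp}), the sum over $k$ in $\Psi_{i,a}$ is at most
$C\|Y\|$ in absolute value. Summing over the coarse pairs gives
$|\Psi_{i,a}|^2\le C\|Y\|^2\sum_jY_j^2/(L\omega_j)$. Also $N_{i,a}\le C\|Y\|^2$.
This proves (\ref{b1}).

By (\ref{supp}) and the triangle inequality in $k$,
\[
|\Psi_{i,a}|\le C\sum_k|\bar\phi_kY_k|
\Big(\sum_j\frac{Y_j^2}{p_a\sigma_j^2}\cdot\frac{\sigma_j}{d_i\sigma_k}\Big)^{1/2}
\le C\,\Theta\Big(\frac U{p_ad_i}\Big)^{1/2}.
\]
Only indices with $\sigma_j^2\le L/(p_ad_i)$ occur in $N_{i,a}$, so
$N_{i,a}\le\Theta^2(L/(p_ad_i))^{1/2}$. Now (\ref{Theta}) gives (\ref{b2}).

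For (\ref{b3}), write $\tau=\sigma_k/\sigma_j$ and
\[
t_{ijk}=\sqrt\tau\sum_{I\ni i,\ |I|\ge\tau d_i}|u_{I,j}|\,|I|^{-1/2}.
\]
By the Cauchy--Schwarz inequality and a geometric sum,
\[
t_{ijk}^2\le C\sum_{I:\,|I|\ge\tau d_i}u_{I,j}^2\Big(\frac\tau{|I|d_i}\Big)^{1/2}.
\]
Since $\sum_{i:d_i\le v}d_i^{-1/2}\le4\sqrt v$, it follows that
$\sum_{i,j}t_{ijk}^2\le C|u|^2$ for each $k$. On the other hand, by
(\ref{supp}),
\[
|\langle u,\Psi_{i,a}\rangle|
\le\frac C{\sqrt{p_a}}\sum_k\frac{|\bar\phi_kY_k|}{\sqrt{\sigma_k}}
\sum_j\frac{|Y_j|}{\sqrt{\sigma_j}}\,t_{ijk}
\le C\sqrt{\frac U{p_a}}\sum_k\frac{|\bar\phi_kY_k|}{\sqrt{\sigma_k}}
\Big(\sum_jt_{ijk}^2\Big)^{1/2}.
\]
Take the $\ell^2$ norm in $i$ and use (\ref{Theta}) to obtain (\ref{b3}).

Let $\mathcal B_a(Y)$ be the set of $i$ for which $\sqrt L|\Psi_{i,a}(Y)|>1$ or
$N_{i,a}(Y)>1$. By (\ref{b2}) it has at most $CL\Gamma_a$ elements. Lemma
\ref{moments} and (\ref{sumcells}) therefore give
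\begin{equation}\label{bad}
\sum_i\int p_aE\big[e^{c\Lambda};\,i\in\mathcal B_a(Y)\big]\,\nu(da)\le CL .
\end{equation}

\smallskip\noindent\textbf{Step 3. The terms containing $f''$.}
By (\ref{supp}), (\ref{ev}) and (\ref{sumcells}),
\begin{equation}\label{fine}
\int\rho_a(f'')^2\,\nu(da)\le2L\int\sum_j\omega_j\bar\phi_j^2\,\nu(da)\le CL .
\end{equation}
Next, $\int\hat\rho_a(f'')^2\,d\nu$ is the sum of the independent variables
$\Xi_i=\int\pi_{i,a}N_{i,a}(Y_i^a)\,d\nu$. For a small constant $c'>0$,
(\ref{b1}) gives
\[
e^{c'N_{i,a}}-1\le N_{i,a}+e^{c\Lambda}1\{i\in\mathcal B_a\}.
\]
Apply Jensen's inequality for the probability measure $\pi_{i,a}\nu(da)$, and
then (\ref{tiltY}), (\ref{fine}) and (\ref{bad}). The result is
$\sum_iE(e^{c'\Xi_i}-1)\le CL$. By (\ref{chernoff}), $\sum_i\Xi_i\le CL$ with
probability at least $1-e^{-L}$.

\smallskip\noindent\textbf{Step 4. The term containing $R_af$.}
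Regard $V_i=(V_{i,a})_a$ as independent elements of $L^2(\nu;\ell^2)$, with
zeros at the pairs that are not coarse. Then
$\int|R_af|^2\,d\nu=\|\sum_i(V_i-EV_i)\|^2$. We check the three conditions of
Lemma \ref{conc}. By (\ref{tilt}),
\begin{gather*}
\|V_i\|^2\le\int\pi_{i,a}|\Psi_{i,a}(Y_i^a)|^2\,\nu(da),\\
\langle u,V_i\rangle^2\le\int\pi_{i,a}\langle u(a),\Psi_{i,a}(Y_i^a)\rangle^2\,\nu(da).
\end{gather*}
Take expectations by (\ref{tiltY}), and use (\ref{b2}), (\ref{b3}) and
(\ref{sumcells}). This gives
\[
\sum_iE\|V_i\|^2\le C\sum_id_i^{-1}\le CL,\qquad
\sum_iE\langle u,V_i\rangle^2\le C\|u\|^2 .
\]
For the third condition, note that
$\Upsilon(v)=(\cosh(c'\sqrt v)-\cosh c')_+$ is convex and nondecreasing on
$[0,\infty)$ and vanishes on $[0,1]$. For small $c'$, Jensen's inequality and
(\ref{b1}) give
\begin{align*}
e^{c'\sqrt L\|V_i\|}1\{\sqrt L\|V_i\|>2\}&\le C\,\Upsilon(L\|V_i\|^2)\\
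&\le C\int\pi_{i,a}\,e^{c\Lambda(Y_i^a)}1\{i\in\mathcal B_a(Y_i^a)\}\,\nu(da).
\end{align*}
By (\ref{tiltY}) and (\ref{bad}), the expectations sum to at most $CL$. Lemma
\ref{conc} shows that $\int|R_af|^2\,d\nu\le CL$ with probability at least
$1-2e^{-L}$. Together with Step 3 and (\ref{qseq}), this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
First let $n\ge2$ be a power of two, and let $\TT\subset\TT_n$ be finite. For
$r\le r_n$ put
\[
Q^*_{r,b}=\min_{K\in\mathcal K}\ \max_{m\le n,\ (s,x)\in\TT}Q_K(f^{m,s,x}).
\]
Let $K_{r,b}$ be the first member of a fixed dense sequence in $\mathcal K$ that
comes within $1$ of this minimum. This choice does not involve $L$.

At points with $|\theta|>n$, every $K$ satisfies
$Q_K(f^{m,s,x})\le4n\chi_r(\theta)^2\le C$. At most $n^C$ points of $\TT_n$ have
$|\theta|\le n$. Lemma \ref{seq}, implication (\ref{key}) and a union bound
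therefore give
\[
P\{Q^*_{r,b}>CL\}\le n^Ce^{-L}\qquad\text{for every }L\ge2\log n .
\]
Hence $E\exp(cQ^*_{r,b})\le n^C$, uniformly in $r$, $b$ and $\TT$. The measure
$\mu$ in (\ref{V}) has mass at most $C\log n$, so Jensen's inequality yields
$E\exp(c\,\mathcal V_m(s,x)/\log n)\le n^C$. Consequently
\[
P\{\mathcal V_m(s,x)>CL\log n\}\le e^{-L}\qquad(L\ge2\log n).
\]
Apply Lemma \ref{reduce} with $\mathcal M=\{1,\dots,n\}$,
$\mathcal L=[2\log n,\infty)$ and $v=C\log n$. It gives one coupling for which,
for all unit intervals $J$ and all $z\ge0$,
\begin{equation}\label{block}
P\Big\{\max_{m\le n}\sup_{J\times\R}|D_m|>C\sqrt{\log n}\,(\log n+z)\Big\}\le e^{-z}.
\end{equation}

Now cut the positive integers into consecutive blocks of lengths $n_k=2^{2^k}$,
$k\ge0$, and use the couplings (\ref{block}) independently on these blocks.
Given any $n\ge2$, let $k^*$ be the least $k$ with $n_k\ge n$. The blocks
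$0,\dots,k^*$ cover $\{1,\dots,n\}$, and
\[
\log n_{k^*}\le2\log n,\qquad\sum_{k\le k^*}\sqrt{\log n_k}\le C\sqrt{\log n}.
\]
Apply (\ref{block}) to each of these blocks with $z+\log(k^*+1)$ in place of
$z$, and add the errors. This proves (\ref{block}) for all $n\ge2$ on a single
probability space.

Covering $[\log\gamma,\log T]$ by unit intervals gives the inequality of the
theorem. Assertion (\ref{as}) follows from the Borel--Cantelli lemma with
$z=(\eta+2)\log n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
For $j\in\mathbb Z$ apply Theorem \ref{t1} on $[e^j,e^{j+1}]$ with
$z_j=z+1+2\log(2+|j|)$ in place of $z$. We have $\sum_j2e^{-z_j}\le e^{-z}$, and
$w(t)(\log n+z_j)\le C(\log n+z)$ on that interval. This proves the inequality.
The almost sure bound follows with $z=2\log n$. Finally
$t^\kappa\le C_{\kappa,T}w(t)$ on $(0,T]$.
\end{proof}

\section{Appendix}

\subsection{A coupling of two Gaussian vectors}

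The following lemma says that two centered Gaussian vectors that can be coupled
well in each direction can be coupled equally well in all directions at once.
Its proof combines two known ideas. One is the minimax argument of Paty and
Cuturi \cite{PC} for subspace robust Wasserstein distances. The other is the
optimal linear map between Gaussian laws; see Olkin and Pukelsheim \cite{OP}.

\begin{lemma}\label{gauss}
Let $\mathcal F$ be a finite dimensional Euclidean space, let
$A:\mathcal F\to\R^k$ and $S:\mathcal F\to\R^l$ be linear, and let $q$ be a
Hilbertian seminorm with $\big||Af|-|Sf|\big|\le q(f)$ for all $f$. Then there
are jointly Gaussian standard vectors $g\in\R^k$ and $\tilde g\in\R^l$ such that
\[
E\big(\langle Af,g\rangle-\langle Sf,\tilde g\rangle\big)^2\le q(f)^2
\qquad\text{for all }f\in\mathcal F .
\]
\end{lemma}

\begin{proof}
The joint laws in question are parametrized by the contractions
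$K=E\tilde gg^\top$, which form a compact convex set. The covariance matrix
$\Gamma(K)$ of $A^\top g-S^\top\tilde g$ is affine in $K$. Write
$q(f)^2=\langle f,Qf\rangle$. We must show that
\[
\min_K\max_M\tr\big(M(\Gamma(K)-Q)\big)\le0,
\]
where $M$ runs over the positive semidefinite matrices of trace one. By the
minimax theorem, $K$ may be allowed to depend on $M$. After composing $A$, $S$
and $q$ with $M^{1/2}$, it is thus enough to find $K$ with
$\tr\Gamma(K)\le\tr Q$.

For $\eta>0$ let $\Sigma_0=A^\top A+\eta\Id$ and $\Sigma_1=S^\top S+\eta\Id$. We
still have $\big||\Sigma_0^{1/2}f|-|\Sigma_1^{1/2}f|\big|\le q(f)$. The symmetric
matrix
\[
R=\Sigma_0^{-1/2}\big(\Sigma_0^{1/2}\Sigma_1\Sigma_0^{1/2}\big)^{1/2}\Sigma_0^{-1/2}
\]
is positive definite and satisfies $R\Sigma_0R=\Sigma_1$. Let
$Z\sim N(0,\Sigma_0)$, so that $RZ\sim N(0,\Sigma_1)$. In an orthonormal
eigenbasis $(f_j)$ of $R$, each $\langle f_j,RZ\rangle$ is a positive multiple
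of $\langle f_j,Z\rangle$. Hence
\[
E|Z-RZ|^2=\sum_j\big(|\Sigma_0^{1/2}f_j|-|\Sigma_1^{1/2}f_j|\big)^2
\le\sum_jq(f_j)^2=\tr Q .
\]
Let $\eta\to0$ along a subsequence. We obtain a jointly Gaussian pair
$(Z_0,Z_1)$ with covariances $A^\top A$ and $S^\top S$ and with
$E|Z_0-Z_1|^2\le\tr Q$. Let $g$ be the solution of least norm of
$A^\top g=Z_0$, plus an independent standard Gaussian vector in $\ker A^\top$.
Define $\tilde g$ from $S$ and $Z_1$ in the same way. This pair has
$\tr\Gamma(K)\le\tr Q$.
\end{proof}

\subsection{Inequalities for sums of independent variables}

Let $\Xi_i\ge0$ be independent, with $\sum_iE(e^{a\Xi_i}-1)\le bL$ for some
$a,b,L>0$. Then $E\exp(a\sum_i\Xi_i)\le e^{bL}$, and so
\begin{equation}\label{chernoff}
\sum_iE\Xi_i\le\frac{bL}a,\qquad
P\Big\{\sum_i\Xi_i>\frac{(b+1)L}a\Big\}\le e^{-L}.
\end{equation}

We use Talagrand's inequality \cite{Tal} in the following form. For summands
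that are not identically distributed, see Klein and Rio \cite{KR}.

\smallskip\noindent\textbf{Talagrand's inequality.}
\textit{Let $V_1,\dots,V_n$ be independent centered random elements of a
separable Hilbert space. Suppose that $\|V_i\|\le M$ and
$\sum_iE\langle u,V_i\rangle^2\le\sigma^2\|u\|^2$ for all $u$. Then, with an
absolute constant $C$, for all $L>0$,}
\[
P\Big\{\Big\|\sum_iV_i\Big\|>
C\Big(E\Big\|\sum_iV_i\Big\|+\sigma\sqrt L+ML\Big)\Big\}\le e^{-L}.
\]

\begin{lemma}\label{conc}
Let $V_1,\dots,V_n$ be independent random elements of a separable Hilbert space,
and let $a,b>0$ and $L\ge1$. Suppose that
\begin{gather*}
\sum_iE\|V_i\|^2\le bL,\qquad
\sum_iE\langle u,V_i\rangle^2\le b\|u\|^2\ \text{ for all }u,\\
\sum_iE\big[e^{a\sqrt L\|V_i\|};\ \sqrt L\|V_i\|>b\big]\le bL .
\end{gather*}
Then $P\{\|\sum_i(V_i-EV_i)\|>C_{a,b}\sqrt L\}\le2e^{-L}$.
\end{lemma}

\begin{proof}
Let $V_i'=V_i1\{\sqrt L\|V_i\|\le b\}$. Talagrand's inequality applies to
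$V_i'-EV_i'$ with $M=2b/\sqrt L$ and $\sigma^2=b$. The expected norm of their
sum is at most $\sqrt{bL}$. The remainder and its mean are handled by
(\ref{chernoff}), applied to $\Xi_i=\sqrt L\|V_i-V_i'\|$.
\end{proof}

\subsection{Facts on Gaussian processes, martingales and gluing}

\noindent\textbf{Hypercontractivity} (Nelson \cite{Nel}). For a centered
Gaussian process $\zeta$ with independent copy $\tilde\zeta$, the
Ornstein--Uhlenbeck semigroup is given by Mehler's formula
$P_tF(\zeta)=E[F(e^{-t}\zeta+\sqrt{1-e^{-2t}}\,\tilde\zeta)\mid\zeta]$. It
multiplies the $k$th Wiener chaos by $e^{-kt}$, and
\begin{equation}\label{nelson}
\|P_tF\|_{L^{p'}}\le\|F\|_{L^p}\qquad\text{for }p>1,\ p'=1+e^{2t}(p-1).
\end{equation}

\smallskip\noindent\textbf{The inequalities of Dudley and Borell}
\cite[Corollary 2.2.8 and Proposition A.2.1]{VW}. Let $Z$ be a separable
centered Gaussian process with covering numbers $N(u)$ in its $L^2$ metric. Then
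\[
E\sup_{s,t}|Z_s-Z_t|\le C\int_0^\infty\sqrt{\log N(u)}\,du .
\]
If $Z$ is bounded and its variances are at most $\sigma^2$, then for $u>0$
\[
P\{\sup|Z|>E\sup|Z|+u\}\le e^{-u^2/(2\sigma^2)}.
\]

\smallskip\noindent\textbf{The exponential martingale inequality.} A continuous
martingale $M$ starting at zero satisfies, for $u,v>0$,
\begin{equation}\label{expmart}
P\{|M_r|>u,\ \langle M\rangle_r\le v\}\le2e^{-u^2/(2v)}.
\end{equation}

\smallskip\noindent\textbf{The gluing lemma} (Berkes and Philipp
\cite[Lemma A1]{BP}). If $S_1,S_2,S_3$ are Polish spaces, then two laws on
$S_1\times S_2$ and $S_2\times S_3$ with a common $S_2$ marginal are both
marginals of one law on $S_1\times S_2\times S_3$.

\begin{thebibliography}{99}

\bibitem{Beck} J. Beck, Lower bounds on the approximation of the multivariate
empirical process. \textit{Z. Wahrsch. Verw. Gebiete} \textbf{70} (1985),
289--306.

\bibitem{BP} I. Berkes and W. Philipp, Approximation theorems for independent
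and weakly dependent random vectors. \textit{Ann. Probab.} \textbf{7} (1979),
29--54.

\bibitem{BM} P. Berthet and D. M. Mason, Revisiting two strong approximation
results of Dudley and Philipp. In \textit{High Dimensional Probability}, IMS
Lecture Notes Monogr. Ser. \textbf{51} (2006), 155--172.

\bibitem{CL} N. Castelle and F. Laurent-Bonvalot, Strong approximations of
bivariate uniform empirical processes. \textit{Ann. Inst. H. Poincar\'e Probab.
Statist.} \textbf{34} (1998), 425--480.

\bibitem{CMU} M. D. Cattaneo, R. P. Masini and W. G. Underwood, Higher-order
Yurinskii coupling. arXiv:2611.41795 (2026).

\bibitem{CM} R. Cioczek-Georges and B. B. Mandelbrot, Alternative micropulses
and fractional Brownian motion. \textit{Stochastic Process. Appl.} \textbf{64}
(1996), 143--152.

\bibitem{EMZ} R. Eldan, D. Mikulincer and A. Zhai, The CLT in high dimensions:
quantitative bounds via martingale embedding. \textit{Ann. Probab.} \textbf{48}
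(2020), 2494--2524.

\bibitem{KM} P. Kevei and D. M. Mason, Couplings and strong approximations to
time dependent empirical processes based on i.i.d.\ fractional Brownian motions.
arXiv:1308.4939.

\bibitem{KM2} P. Kevei and D. M. Mason, Bahadur--Kiefer representations for time
dependent quantile processes. arXiv:1606.06045.

\bibitem{KR} T. Klein and E. Rio, Concentration around the mean for maxima of
empirical processes. \textit{Ann. Probab.} \textbf{33} (2005), 1060--1077.

\bibitem{KMT} J. Koml\'os, P. Major and G. Tusn\'ady, An approximation of
partial sums of independent RV's, and the sample DF. I. \textit{Z. Wahrsch.
Verw. Gebiete} \textbf{32} (1975), 111--131.

\bibitem{KKZ} J. Kuelbs, T. Kurtz and J. Zinn, A CLT for empirical processes
involving time-dependent data. \textit{Ann. Probab.} \textbf{41} (2013),
785--816.

\bibitem{Nel} E. Nelson, The free Markoff field. \textit{J. Funct. Anal.}
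\textbf{12} (1973), 211--227.

\bibitem{OP} I. Olkin and F. Pukelsheim, The distance between two random vectors
with given dispersion matrices. \textit{Linear Algebra Appl.} \textbf{48}
(1982), 257--263.

\bibitem{PC} F.-P. Paty and M. Cuturi, Subspace robust Wasserstein distances.
arXiv:1901.08949 (2019).

\bibitem{Rio} E. Rio, Local invariance principles and their application to
density estimation. \textit{Probab. Theory Related Fields} \textbf{98} (1994),
21--45.

\bibitem{Tal} M. Talagrand, New concentration inequalities in product spaces.
\textit{Invent. Math.} \textbf{126} (1996), 505--563.

\bibitem{VW} A. W. van der Vaart and J. A. Wellner, \textit{Weak Convergence and
Empirical Processes}. Springer, New York, 1996.

\end{thebibliography}

\end{document}
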